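\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\epsilon}
\newcommand{\bu}{\bullet}
\newcommand{\1}{\mathbf{1}}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
\newcommand{\half}[1]{\tfrac{#1}{2}}

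\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Jacquet modules of classical groups and the Lusztig--Vogan module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the composition factors, with their multiplicities, of the Jacquet modules of
all irreducible representations of $p$-adic split odd special orthogonal groups and symplectic groups.
No condition is imposed on the $L$-parameter.
Each multiplicity is a structure constant for the action of the Kazhdan--Lusztig basis of a product of
symmetric groups on a Lusztig--Vogan module, divided by the order of a stabilizer.
For tempered representations and standard modules we also obtain a closed formula with integer
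coefficients in which no Kazhdan--Lusztig polynomial occurs.
The main tool is a Clifford module, in which Jordan blocks may have any length and come in any order.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a reductive group over a $p$-adic field $F$, and let $P$ be a parabolic subgroup with Levi factor $M$.
The normalized Jacquet functor $\Jac_P$ is exact and preserves finite length.
An irreducible representation $\pi$ of $G(F)$ therefore determines a finite list of irreducible
representations of $M(F)$, the composition factors of $\Jac_P(\pi)$.
These lists decide whether $\pi$ is tempered, they are the usual means of decomposing induced representations,
and they underlie M{\oe}glin's construction of $A$-packets.
One would like to read them off from the $L$-parameter of $\pi$.

We consider this problem for the split groups $\SO_{2n+1}$ and $\Sp_{2n}$.
Write $\mu^*(\pi)$ for the sum of the semisimplified Jacquet modules of $\pi$ along the standard parabolic
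subgroups with Levi factor $\GL_k\times G_{n-k}$, $0\le k\le n$.
The other Jacquet modules are obtained by iterating $\mu^*$.
Atobe \cite{At1} gave an algorithm for $\mu^*(\pi)$ when the $L$-parameter of $\pi$ is generic.
It iterates a formula for the derivatives $\Jac_{\rho|\cdot|^x}$ and inverts a matrix that depends on the parameter.
Its output is a rational combination of standard modules.
Here we remove the hypothesis of genericity, and we give a formula for the multiplicity of each composition factor.

\medskip
The first main theorem (Theorem \ref{main1}) concerns standard modules.
For a tempered representation of good parity, with Jordan blocks $x_1,\dots,x_t$ listed in decreasing order
and signs $\ep_1,\dots,\ep_t$, it reads
\[
\mu^*\bigl(\pi(x_1^{\ep_1},\dots,x_t^{\ep_t})\bigr)
=\sum_{u_1\le x_1,\dots,u_t\le x_t}[x_1,u_1+1]\times\dots\times[x_t,u_t+1]\otimes\pair{u_1^{\ep_1},\dots,u_t^{\ep_t}}.
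\]
Here $[x,y]$ is the essentially square-integrable representation attached to a segment.
The $u_i$ may be negative, and they need not decrease.
The symbol on the right is turned into an integral combination of standard modules by two straightening rules,
which come from the relations of a Clifford algebra.

The other two main theorems concern an arbitrary irreducible representation $\pi$.
Let $N$ be the number of irreducible summands of its $L$-parameter.
We attach to $\pi$ a Young subgroup $W\subset S_N$, a Lusztig--Vogan module for $W$, an element $L_\gamma$ of
its canonical basis, and a dominant weight $X$.
Elements of this module can be evaluated at weights.
Theorem \ref{main2} says that the value of $L_\gamma$ at any dominant weight is irreducible or zero,
and identifies it. In particular $\pi=L_\gamma(X)$.
Theorem \ref{main3} then gives
\[
\mu^*(\pi)=\sum_{U\text{ dominant}}\ \sum_{y\in W}\ \sum_{\gamma'}\frac{h_{y,\gamma}^{\gamma'}}{|W_U|}\;
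\tau_y(X,U)\otimes L_{\gamma'}(U),
\qquad\text{where }\ C_yL_\gamma=\sum_{\gamma'}h_{y,\gamma}^{\gamma'}L_{\gamma'},
\]
and $C_y$ is the Kazhdan--Lusztig basis of $\Z[W]$.
The nonzero representations $\tau_y(X,U)\otimes L_{\gamma'}(U)$ are irreducible and pairwise non-isomorphic,
and their $L$-parameters are explicit.
So the formula has no cancellation, and it lists the composition factors.
Conversely, these structure constants all occur as multiplicities (Corollary \ref{sharp}),
so they cannot be avoided.

\medskip
We now compare this with earlier work.
Full Jacquet modules were known in closed form for special families, such as representations of segment type
\cite{MT} and ladder representations \cite{At2}.
For general $\pi$, Atobe and M\'inguez \cite{AM} computed highest derivatives.
Solleveld \cite{So} proved the $p$-adic Kazhdan--Lusztig conjecture for classical groups, for the parametrization
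of Aubert--Moussaoui--Solleveld \cite{AMS}, which agrees with Arthur's.
Combined with the algorithms of Lusztig \cite{Lu} and of \cite{At1}, this allows one in principle to compute any
given example, but it does not give a formula.
Barchini and Trapa \cite{BT} matched intersection cohomology polynomials for unipotent representations with
Kazhdan--Lusztig--Vogan polynomials of other symmetric pairs.

The closest work is that of Deng, Huang, Xu and Zhao \cite{DHXZ}.
For unramified parameters all of whose segments straddle the origin, they compare the geometry of parameters with
that of the real groups $\mathrm{U}(p,q)$, and they relate derivatives to translation functors.
Proposition \ref{large} below is their geometric comparison, adapted to arbitrary cuspidal lines.
The Clifford module is what lets us continue coherent families past the origin.
This is needed to reach every irreducible representation, and also to describe the full Jacquet module
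of a representation in their range.
For general linear groups, the analogous ideas are found in \cite{Z2,AS,Su,De,CW,Hu}.
The device of raising the exponents and returning by Jacquet functors is M{\oe}glin's.

Our two main inputs are Atobe's formula for first derivatives (Theorem \ref{der}) and the
$p$-adic Kazhdan--Lusztig theorem (Theorem \ref{KL}).
The second is not used for Theorem \ref{main1}.
We say nothing about extensions between the composition factors.

\medskip
In \S\ref{s2} and \S\ref{s3} we collect the results that we quote.
The main theorems are stated in \S\ref{s4}, together with examples, and they are proved in \S\ref{s5}.

\subsection*{Notation}
The field $F$ is a finite extension of $\Q_p$, with Weil group $W_F$.
Let $\CC$ be the set of classes of irreducible supercuspidal representations of the groups $\GL_d(F)$, $d\ge1$.
We also view them as irreducible representations of $W_F$.
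If $a=\rho|\cdot|^x\in\CC$ with $\rho$ a unitary representation of $\GL_d(F)$ and $x$ real, we put
$e(a)=x$ and $d(a)=d$.
We write $a+k=a|\cdot|^k$, and $a^\vee$ for the contragredient.
A \textbf{line} is a subset $\ell=a+\Z$ of $\CC$. It is totally ordered by $e$.
An inequality between elements of $\CC$ includes the assertion that they lie on the same line.
The irreducible $k$-dimensional representation of $\SL_2(\C)$ is $S_k$, except that $S_N$ denotes the symmetric group.
Identities between representations of $p$-adic groups are identities in Grothendieck groups.

\section{Induced representations and Jacquet modules}\label{s2}

\subsection{General linear groups}
Let $\RR=\bigoplus_{k\ge0}\RR_k$, where $\RR_k$ is the Grothendieck group of finite length representations of $\GL_k(F)$.
It is a commutative ring under normalized parabolic induction $\times$.
For $a\ge b$, let $[a,b]$ be the unique irreducible subrepresentation of $a\times(a-1)\times\dots\times b$.
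We put $[a,a+1]=1$, and $[a,b]=0$ if $b>a+1$.
When $b$ lies on the line of $a^\vee$, we write
\[
\Delta(a,b)=[a,b^\vee].
\]
Then $\Delta(a,b)^\vee=\Delta(b,a)$.
This element is $1$ if $e(a)+e(b)=-1$, and it is $0$ if $e(a)+e(b)<-1$.

For $c\in\CC$ and $\tau\in\RR_k$, let $\Jac_c(\tau)\in\RR_{k-d(c)}$ be the coefficient of $c$ in the Jacquet
module of $\tau$ of type $(d(c),k-d(c))$.
By \cite{Z1}, the operator $\Jac_c$ is a derivation of $\RR$, and
\begin{equation}\label{jacseg}
\Jac_c[a,b]=\delta_{c,a}\,[a-1,b].
\end{equation}
The minimal Jacquet modules of the irreducible representations of $\GL_k(F)$ are linearly independent
(see \cite{Z1} or \cite[\S2.1]{At1}). Hence
\begin{equation}\label{inj}
\text{if $\tau\in\RR_k$ with $k>0$, and $\Jac_c(\tau)=0$ for all $c\in\CC$, then $\tau=0$.}
\end{equation}

A \textbf{frame} is a sequence of lines $(\ell_1,\dots,\ell_N)$ in which equal lines are consecutive.
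Its set of \textbf{weights} is $\Lambda=\ell_1\times\dots\times\ell_N$, and its Weyl group is
\[
W=\{w\in S_N\mid \ell_{w(i)}=\ell_i\text{ for all }i\}.
\]
For $X=(x_1,\dots,x_N)\in\Lambda$ and $w\in W$, put $Xw=(x_{w(1)},\dots,x_{w(N)})$.
Let $W_X$ be the stabilizer of $X$, and let $X^{(i)}$ be obtained from $X$ by replacing $x_i$ with $x_i-1$.
We call $X$ \textbf{dominant} if $x_i\ge x_{i+1}$ whenever $\ell_i=\ell_{i+1}$.
For $X,U\in\Lambda$, put
\[
D(X,U)=[x_1,u_1+1]\times\dots\times[x_N,u_N+1]\in\RR.
\]
This is zero unless $u_i\le x_i$ for all $i$.

Suppose that $X$ and $U$ are dominant, and let $y\in W$.
If $y$ is the longest element of $W_UyW_X$ and $u_{y(i)}\le x_i$ for all $i$, let $\tau_y(X,U)$ be the
Langlands quotient attached to the nonempty segments among the $[x_i,u_{y(i)}+1]$.
Otherwise put $\tau_y(X,U)=0$.
Let $P_{w,y}$ be the Kazhdan--Lusztig polynomials of $W$.

\begin{thm}[\cite{Z2,AS,Su}; see also \cite{He} and {\cite[\S10]{LM}}]\label{GL}
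For dominant $X,U\in\Lambda$ and $w\in W$,
\[
D(X,Uw)=\sum_{y\in W}P_{w,y}(1)\,\tau_y(X,U).
\]
\end{thm}

\subsection{Odd orthogonal and symplectic groups}
We fix one of the two families of split groups, $G_n=\SO_{2n+1}$ or $G_n=\Sp_{2n}$.
Let $\RR(G)$ be the sum over $n\ge0$ of the Grothendieck groups of finite length representations of $G_n(F)$.
Normalized induction $\rtimes$ makes it an $\RR$-module, in which $\tau\rtimes\pi=\tau^\vee\rtimes\pi$.
Let $P_k\subset G_n$ be the standard parabolic subgroup with Levi factor $\GL_k\times G_{n-k}$, and put
\[
\mu^*(\pi)=\sum_{k=0}^n\Jac_{P_k}(\pi)\in\RR\otimes\RR(G).
\]
For $c\in\CC$, let $\Jac_c(\pi)\in\RR(G)$ be the coefficient of $c$ in $\mu^*(\pi)$.
The transitivity of Jacquet functors gives
\begin{equation}\label{trans}
(\Jac_c\otimes\id)\circ\mu^*=\mu^*\circ\Jac_c.
\end{equation}
A special case of Tadi\'c's formula \cite{T} is
\begin{equation}\label{tadic}
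\Jac_c\bigl(\Delta(a,b)\rtimes\pi\bigr)
=\bigl(\delta_{c,a}\Delta(a-1,b)+\delta_{c,b}\Delta(a,b-1)\bigr)\rtimes\pi+\Delta(a,b)\rtimes\Jac_c(\pi).
\end{equation}
The next lemma is well known (compare \cite[\S3]{AM}).

\begin{lem}\label{isotypic}
Let $\pi$ be irreducible with $\Jac_c\Jac_c(\pi)=0$.
Then $\Jac_c(\pi)$ is a non-negative multiple of an irreducible representation.
\end{lem}
\begin{proof}
Assume that $\Jac_c(\pi)\neq0$.
By Frobenius reciprocity, $\pi$ embeds in $c\rtimes\sigma$ for an irreducible constituent $\sigma$ of
$\Jac_c(\pi)$; see \cite[Lemma 5.3]{X}.
The hypothesis gives $\Jac_c(\sigma)=0$.
Since $c=\Delta(c,c^\vee)$, formula \eqref{tadic} shows that $\Jac_c(c\rtimes\sigma)$ is $\sigma$ or $2\sigma$.
\end{proof}

\section{Local Langlands correspondence}\label{s3}

\subsection{$L$-parameters}
We write $[a,b]$ and $\Delta(a,b)$ also for the corresponding representations of $W_F\times\SL_2(\C)$.
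Each irreducible representation of this group is $\Delta(a,b)$ for a unique pair with $e(a)+e(b)\ge0$.
For example, $\Delta(a,a)=\rho\boxtimes S_{2x+1}$ if $a=\rho|\cdot|^x$ with $\rho$ self-dual.

A \textbf{parameter} is a representation $\phi$ of $W_F\times\SL_2(\C)$, semisimple on $W_F$,
that is symplectic if $G_n=\SO_{2n+1}$ and orthogonal if $G_n=\Sp_{2n}$.
For now we put no condition on its dimension or determinant.
A line $\ell=\ell^\vee$ is \textbf{good} if $\Delta(a,a)$ is a parameter for all $a\in\ell$ with $e(a)\ge0$,
and \textbf{bad} otherwise. We apply the same words to the elements of $\ell$.
A line with $\ell\ne\ell^\vee$ is neither good nor bad.

Let $n_\phi(a,b)$ be the multiplicity of $\Delta(a,b)$ in $\phi$.
Then $\phi$ is a parameter if and only if $n_\phi$ is symmetric and $n_\phi(a,a)$ is even for all bad $a$.
The component group of the centralizer of $\phi$ in the full isometry group is
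\[
A_\phi=\bigoplus_{a\text{ good},\ n_\phi(a,a)>0}(\Z/2\Z)\,\alpha_a.
\]
A character $\eta$ of $A_\phi$ is a family of signs $\eta_a=\eta(\alpha_a)$.
We call the pair $(\phi,\eta)$ \textbf{relevant} if $\prod_a\eta_a^{n_\phi(a,a)}=1$ and,
in the case $G_n=\Sp_{2n}$, the parameter $\phi$ has odd dimension and trivial determinant.

\subsection{The correspondence and first derivatives}
Fix Whittaker data as in \cite[\S3.2]{At1}.
By Arthur \cite{Ar} and the Langlands classification, the irreducible representations of the groups $G_n(F)$
correspond bijectively to the relevant pairs.
We write $\pi(\phi,\eta)$ for the irreducible representation and $I(\phi,\eta)$ for its standard module.
\emph{Both are defined to be zero if $(\phi,\eta)$ is not relevant.}
The description of tempered induction (see \cite{Ar} and \cite[Theorem 3.1]{At1}) gives, for $e(a)+e(b)\ge0$,
\begin{equation}\label{ind}
\Delta(a,b)\rtimes I(\phi,\eta)=\sum_{\eta'|A_\phi=\eta}I\bigl(\phi\oplus\Delta(a,b)\oplus\Delta(b,a),\eta'\bigr).
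\end{equation}
The sum has two terms if $a=b$ is good and $n_\phi(a,a)=0$, and one term otherwise.

For a multiset of good elements $a_i$ with signs $\ep_i$, we define $\pi(a_1^{\ep_1},\dots,a_t^{\ep_t})$ as follows.
It is zero if some $a$ occurs with both signs, or some $e(a_i)\le-1$, or some $e(a_i)=-\half1$ with $\ep_i=-$.
Otherwise we delete the entries with $e(a_i)=-\half1$, and take $\pi(\phi,\eta)$ with
$\phi=\bigoplus_i\Delta(a_i,a_i)$ and $\eta_{a_i}=\ep_i$.
The nonzero representations of this form are the tempered representations of good parity.

\begin{thm}[Atobe {\cite[Lemma 4.1, Theorem 4.2]{At1}}, extending {\cite[Lemma 7.3]{X}}]\label{der}
Let $c\in\CC$, and let $T$ be a multiset of signed good elements $a\neq c$ with $e(a)\ge0$.
Then $\Jac_c\,\pi(T)=0$. If $c$ is good and $e(c)\ge0$, then
\begin{align*}
\Jac_c\,\pi(T,c^\ep)&=\pi\bigl(T,(c-1)^\ep\bigr),\\
\Jac_c\,\pi(T,c^\ep,c^\ep)&=\Delta(c,c-1)\rtimes\pi(T)
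+\pi\bigl(T,c^\ep,(c-1)^\ep\bigr)-\pi\bigl(T,c^{-\ep},(c-1)^{-\ep}\bigr).
\end{align*}
\end{thm}

The reference treats the case where the pair on the left is relevant.
In the remaining case all terms vanish, since the product of the signs, the parity of the dimension and the
determinant are the same in every term.

\subsection{The $p$-adic Kazhdan--Lusztig theorem}
Let $\phi$ be a parameter on a space $V$. Its infinitesimal parameter is
$\lambda(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.
Let $H_\lambda$ be the centralizer of $\lambda$ in the isometry group of $V$.
Let $\VV_\lambda$ be the space of $\xi$ in the Lie algebra of the isometry group such that
$\lambda(w)\xi\lambda(w)^{-1}=|w|\xi$ for all $w\in W_F$.

Write $V=\bigoplus_{c\in\CC}c^\vee\otimes V_c$ as a representation of $\lambda$.
The form on $V$ puts $V_c$ and $V_{c^\vee}$ in duality.
An element $\xi\in\VV_\lambda$ is a family of maps $\xi_c\colon V_c\to V_{c-1}$ such that
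$\xi_{c^\vee+1}$ is, up to a fixed sign, the transpose of $\xi_c$.
The $H_\lambda$-orbits in $\VV_\lambda$ correspond to the parameters with infinitesimal parameter $\lambda$.
On the orbit $\OO_\phi$, the operator $\xi$ has $n_\phi(a,b)$ Jordan strings that run from $V_a$ to $V_{b^\vee}$.
The irreducible equivariant local systems $\LL_\eta$ on $\OO_\phi$ correspond to the characters $\eta$ of $A_\phi$.

\begin{thm}[Solleveld {\cite[Theorem E]{So}}, with {\cite[Theorem D]{AMS}}]\label{KL}
Let $(\phi,\eta)$ be relevant, with infinitesimal parameter $\lambda$. Then
\[
I(\phi,\eta)=\sum_{(\phi',\eta')}\ \sum_{k\in\Z}
\bigl[\mathcal{H}^k\IC(\OO_{\phi'},\LL_{\eta'})|_{\OO_\phi}:\LL_\eta\bigr]\;\pi(\phi',\eta'),
\]
where $(\phi',\eta')$ runs over the relevant pairs with infinitesimal parameter $\lambda$.
\end{thm}

The formula is proved in \cite{So} for the parametrization constructed in \cite{AMS},
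and \cite[Theorem D]{AMS} identifies that parametrization with the endoscopic one.
For $G_n=\Sp_{2n}$, our group $H_\lambda$ is the product of the centralizer in $\SO_{2n+1}(\C)$ with $\{\pm1\}$.
Relevance means that $-1$ acts trivially on $\LL_\eta$, so the extra factor changes nothing.

For $e(a)+e(b)\ge0$, the composite map $V_a\to V_{b^\vee}$ has rank
\[
r_{a,b}(\phi)=\sum_{a'\ge a,\ b'\ge b}n_\phi(a',b')
\]
on $\OO_\phi$. These ranks determine $\phi$, and they are lower semicontinuous.
Let $|\phi|$ be their sum. Theorem \ref{KL} implies that
\begin{equation}\label{tri}
I(\phi,\eta)-\pi(\phi,\eta)\ \text{ is a sum of representations $\pi(\phi',\eta')$ with $|\phi'|>|\phi|$.}
\end{equation}

\section{Description of Jacquet modules}\label{s4}

\subsection{Statements for standard modules}
We first extend the notation for tempered representations to arbitrary sequences.

\begin{prop}\label{symbol}
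There is a unique way to attach an element $\pair{a_1^{\ep_1},\dots,a_t^{\ep_t}}\in\RR(G)$ to every finite
sequence of signed good elements so that the following hold.
\begin{enumerate}
\item If the $a_i$ decrease weakly along each line, the element is $\pi(a_1^{\ep_1},\dots,a_t^{\ep_t})$.
\item Adjacent entries on different lines commute.
\item If $a$ and $b$ lie on the same line, then for all sequences $T$ and $T'$,
\begin{align}
\pair{T,a^\ep,b^{-\ep},T'}&=-\pair{T,b^\ep,a^{-\ep},T'},\label{S1}\\
\pair{T,a^\ep,b^\ep,T'}&=\Delta(a,b)\rtimes\pair{T,T'}-\pair{T,b^{-\ep},a^{-\ep},T'}.\label{S2}
\end{align}
\end{enumerate}
\end{prop}

When $a<b$, the rules \eqref{S1} and \eqref{S2} shorten the sequence or reduce its number of inversions.
With \eqref{ind}, they express every symbol as an integral combination of standard modules.

Fix a frame $(\ell_1,\dots,\ell_N)$, and let $N_\ell=\#\{i\mid\ell_i=\ell\}$.
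From now on we assume that $N_\ell=N_{\ell^\vee}$ for all $\ell$, and that $N_\ell$ is even for bad $\ell$.
A \textbf{clan} $\gamma=(\iota,\ep)$ consists of
\begin{itemize}
\item an involution $\iota$ of $\{1,\dots,N\}$ with $\ell_{\iota(i)}=\ell_i^\vee$, such that $\ell_i$ is good
whenever $\iota(i)=i$;
\item a sign $\ep_i$ for each fixed point $i$ of $\iota$.
\end{itemize}
Let $j_1<\dots<j_t$ be the fixed points. For any weight $X\in\Lambda$, put
\[
M_\gamma(X)=\Bigl(\prod_{i<\iota(i)}\Delta(x_i,x_{\iota(i)})\Bigr)\rtimes
\pair{x_{j_1}^{\ep_{j_1}},\dots,x_{j_t}^{\ep_{j_t}}}\in\RR(G).
\]
Every standard module has this form.

\begin{thm}\label{main1}
For every clan $\gamma$ and every $X\in\Lambda$,
\[
\mu^*\bigl(M_\gamma(X)\bigr)=\sum_{U\in\Lambda}D(X,U)\otimes M_\gamma(U).
\]
Only finitely many terms are nonzero.
\end{thm}

A standard module with generic parameter is irreducible (see \cite[Theorem 3.2]{At1}).
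So Theorem \ref{main1} already gives a closed formula in all the cases treated in \cite{At1}.

\subsection{Statements for irreducible representations}
Let $\MM$ be the free $\Z$-module with a basis $\{M_\gamma\}$ indexed by the clans.
We define $M(X)$ for $M\in\MM$ by linearity.
For a simple reflection $s=(i,i+1)\in W$ and $\gamma=(\iota,\ep)$, put
\begin{equation}\label{action}
sM_\gamma=
\begin{cases}
-M_\gamma&\text{if $i,i+1$ are fixed by $\iota$ and $\ep_i\ne\ep_{i+1}$},\\
M_{\gamma^\bu}-M_{\gamma^-}&\text{if $i,i+1$ are fixed by $\iota$ and $\ep_i=\ep_{i+1}$},\\
M_{(s\iota s,\,\ep\circ s)}&\text{otherwise}.
\end{cases}
\end{equation}
Here $\gamma^\bu$ is obtained from $\gamma$ by pairing $i$ with $i+1$, and $\gamma^-$ by changing both signs
$\ep_i$ and $\ep_{i+1}$.

\begin{lem}\label{Wmod}
The formulas \eqref{action} define an action of $W$ on $\MM$, and $(wM)(X)=M(Xw)$.
\end{lem}

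The module $\MM$ has a second basis.
Choose complex vector spaces $E_\ell$ of dimension $N_\ell$, and one perfect pairing
$E_\ell\times E_{\ell^\vee}\to\C$ for each set $\{\ell,\ell^\vee\}$.
The pairing is to be symmetric if $\ell$ is good and alternating if $\ell$ is bad.
Let $K\subset\prod_\ell\GL(E_\ell)$ be the group preserving the pairings.
It is a product of orthogonal, symplectic and general linear groups.
Let $\BB$ be the product of the full flag varieties of the $E_\ell$.

A point of $\BB$ can be written as $F_i=\mathrm{span}\{v_k\mid k\le i,\ \ell_k=\ell_i\}$, $1\le i\le N$,
for a basis $v_i\in E_{\ell_i}$ in which each $v_i$ pairs nontrivially with exactly one basis vector $v_{\iota(i)}$.
The involution $\iota$ classifies the $K$-orbits $\OO_\iota$ (see \cite{RS}).
The component group of the stabilizer has as a basis over $\Z/2\Z$ the sign changes of the $v_i$ with $\iota(i)=i$.
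Thus a clan $\gamma=(\iota,\ep)$ is the same as an irreducible equivariant local system $\LL_\gamma$ on an orbit.
Put
\[
p_{\gamma,\gamma'}=\sum_k\bigl[\mathcal{H}^k\IC(\LL_{\gamma'})|_{\OO_\iota}:\LL_\gamma\bigr].
\]
This is the value at $1$ of a Kazhdan--Lusztig--Vogan polynomial, and it is computed by the recursion of \cite{LV}.
The matrix $(p_{\gamma,\gamma'})$ is unitriangular for the closure order.
Define $L_\gamma\in\MM$, $C_y\in\Z[W]$ and $h_{y,\gamma}^{\gamma'}\in\Z$ by
\[
M_\gamma=\sum_{\gamma'}p_{\gamma,\gamma'}L_{\gamma'},\qquad
C_y=\sum_{w\in W}P_{w,y}(1)\,w,\qquad
C_yL_\gamma=\sum_{\gamma'}h_{y,\gamma}^{\gamma'}L_{\gamma'}.
\]
These objects depend only on the numbers $N_\ell$ and on which lines are good, bad or dual to each other.

Let $X$ be dominant. Consider the following conditions on a clan $\gamma=(\iota,\ep)$.
\begin{enumerate}
\item[(A1)] If $x_i=x_{i+1}$, then either $\iota(i)<\iota(i+1)$, or $\ell_i$ is bad and $\iota(i)=i+1$.
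\item[(A2)] If $x_i=x_{i+1}$ and $\iota$ fixes $i$ and $i+1$, then $\ep_i=\ep_{i+1}$.
\item[(A3)] $e(x_i)+e(x_{\iota(i)})\ge-1$ for all $i$, and $\ep_i=+$ whenever $\iota(i)=i$ and $e(x_i)=-\half1$.
\end{enumerate}
We call $\gamma$ \textbf{$X$-reduced} if (A1) and (A2) hold, and \textbf{$X$-admissible} if all three hold.
To an $X$-admissible clan we attach the pair $(\phi_{\gamma,X},\eta_{\gamma,X})$ given by
\[
\phi_{\gamma,X}=\bigoplus_{i=1}^N\Delta(x_i,x_{\iota(i)}),\qquad
\eta_{\gamma,X}(\alpha_{x_i})=\ep_i\quad\text{for $\iota(i)=i$ and $e(x_i)\ge0$}.
\]
Empty segments are omitted from the sum.

\begin{thm}\label{main2}
Let $X$ be dominant. Then
\[
L_\gamma(X)=
\begin{cases}
\pi(\phi_{\gamma,X},\eta_{\gamma,X})&\text{if $\gamma$ is $X$-admissible},\\
0&\text{otherwise}.
\end{cases}
\]
Distinct $X$-admissible clans give distinct pairs.
Every irreducible representation $\pi(\phi,\eta)$ equals $L_\gamma(X)$ for a unique clan $\gamma$,
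where $X$ is a dominant weight that lists the first entries $a$ of the irreducible summands $\Delta(a,b)$ of $\phi$,
with multiplicity.
\end{thm}

The clan $\gamma$ in the last assertion is written down in the proof of Lemma \ref{reduced}.

\begin{thm}\label{main3}
Let $\pi=L_\gamma(X)$ be any irreducible representation of $G_n(F)$, with $X$ dominant. Then
\[
\mu^*(\pi)=\sum_{U\text{ dominant}}\ \sum_{y\in W}\ \sum_{\gamma'}
\frac{h_{y,\gamma}^{\gamma'}}{|W_U|}\;\tau_y(X,U)\otimes L_{\gamma'}(U).
\]
The nonzero elements $\tau_y(X,U)\otimes L_{\gamma'}(U)$ are irreducible and pairwise non-isomorphic.
Hence such a representation has multiplicity exactly $h_{y,\gamma}^{\gamma'}/|W_U|$ in the corresponding
Jacquet module of $\pi$, and there are no other composition factors.
\end{thm}

\begin{cor}\label{sharp}
Suppose that $G_n=\SO_{2n+1}$. Let $y\in W$, and let $\gamma,\gamma'$ be clans whose signs have product $+1$.
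Then $h_{y,\gamma}^{\gamma'}$ is the multiplicity of an irreducible representation in a Jacquet module of an
irreducible representation.
\end{cor}
\begin{proof}
Take $X$ and $U$ strictly decreasing on each line, with $e(x_i)>e(u_j)>0$ for all $i,j$.
Then $W_X$ and $W_U$ are trivial, and $L_\gamma(X)$, $\tau_y(X,U)$ and $L_{\gamma'}(U)$ are irreducible.
\end{proof}

\begin{rem}
The module $\MM$ is dual to the module of \cite{LV} for $K$ and $\BB$, specialized at $q=1$.
For a single good line, Vogan's duality \cite{V} identifies it with the coherent continuation representation of the
groups $\mathrm{U}(p,q)$ with $p+q=N$, and \eqref{S2} becomes the Hecht--Schmid identity.
We do not use this interpretation.
\end{rem}

\subsection{Examples}
We take $G_n=\SO_{2n+1}$ and write $x$ for the character $|\cdot|^x$. The line $\half1+\Z$ is good.

\begin{ex}
Let $\pi_\ep=\pi(\half3^\ep,\half3^\ep,\half1^+)$, which has parameter $S_4\oplus S_4\oplus S_2$.
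By Theorem \ref{main1}, the module $\Jac_{P_5}(\pi_\ep)$ is a sum over the $U\le(\half3,\half3,\half1)$
with $u_1+u_2+u_3=-\half3$.
After straightening, the nonzero symbols $\pair{u_1^\ep,u_2^\ep,u_3^+}$ are the following multiples of $\1_{\SO_1}$:
\[
\begin{array}{c|ccccc}
2U&(-5,3,-1)&(-3,1,-1)&(-1,-1,-1)&(-1,-3,1)&(-3,-1,1)\\ \hline
\text{symbol}&1&1&(\ep+1)/2&(\ep+1)/2&(\ep-1)/2
\end{array}
\]
Hence $\Jac_{P_5}(\pi_\ep)=\tau\otimes\1_{\SO_1}$ with
\begin{align*}
\tau={}&[\half3,-\half3]\times[\half1,\half1]+[\half3,-\half1]\times[\half3,\half3]\times[\half1,\half1]\\
&+\half{\ep+1}\,[\half3,\half1]\times[\half3,\half1]\times[\half1,\half1]+\ep\,[\half3,-\half1]\times[\half3,\half1].
\end{align*}
This agrees with \cite[Example 4.6]{At1}, where it is found by inverting a $7\times7$ matrix.
\end{ex}

\begin{ex}
Take $N=3$ and one good line. We write a clan as a word, in which the two letters $\bu$ are paired. Then
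\begin{gather*}
M_{\bu\bu+}=L_{\bu\bu+}+L_{+++}+L_{--+},\qquad M_{+\bu\bu}=L_{+\bu\bu}+L_{+++}+L_{+--},\\
M_{\bu+\bu}=L_{\bu+\bu}+L_{\bu\bu+}+L_{+\bu\bu}+L_{+++},
\end{gather*}
and $M_\gamma=L_\gamma$ for words without $\bu$.
Put $s_i=(i,i+1)$. From \eqref{action} we get
\[
C_{s_1}L_{+\bu\bu}=2L_{+\bu\bu}+L_{\bu+\bu}+L_{+--},\qquad
C_{s_2s_1}L_{+\bu\bu}=L_{+\bu\bu}+2L_{+--},
\]
and $C_yL_{+\bu\bu}=0$ for the three other $y\neq1$.

Let $x_1\ge x_2>x_3\ge-\half1$.
Then $\pi=L_{+\bu\bu}(X)$ is the Langlands quotient of $[x_2,-x_3]\rtimes\pi(x_1^+)$.
This standard module is reducible, so the parameter is not generic.
Writing $\tau_y=\tau_y(X,U)$, we obtain
\begin{align*}
\mu^*(\pi)=\sum_{u_1\ge u_2\ge u_3}\frac1{|W_U|}\Bigl(\tau_1\otimes L_{+\bu\bu}(U)
&+\tau_{s_1}\otimes(2L_{+\bu\bu}+L_{\bu+\bu}+L_{+--})(U)\\
&+\tau_{s_2s_1}\otimes(L_{+\bu\bu}+2L_{+--})(U)\Bigr).
\end{align*}
For $X=(\half1,\half1,-\half1)$, this is the familiar identity
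$\mu^*(\pi)=1\otimes\pi+|\cdot|^{-1/2}\otimes\mathrm{St}_{\SO_3}+\1_{\GL_2}\otimes\1_{\SO_1}$ for $\SO_5(F)$.
\end{ex}

\section{Proof of the main theorems}\label{s5}

\subsection{A Clifford module}
Let $S$ be the polynomial algebra over $\Q$ in variables $\Delta_{a,b}=\Delta_{b,a}$,
where $b$ lies on the line of $a^\vee$ and $e(a)+e(b)\ge0$.
We put $\Delta_{a,b}=1$ if $e(a)+e(b)=-1$, and $\Delta_{a,b}=0$ if $e(a)+e(b)<-1$.

For a good line $\ell$, let $\Cl_\ell$ be the $S$-algebra with generators $\psi_a$, $a\in\ell$, and relations
\[
\psi_a\psi_b+\psi_b\psi_a=2\Delta_{a,b}.
\]
This is the Clifford algebra of a free $S$-module, so the strictly decreasing monomials in the $\psi_a$ form an $S$-basis.
The subalgebra $\Cl_\ell^-$ generated by the $\psi_a$ with $e(a)<0$ has a homomorphism to $S$ given by
\[
\psi_a\mapsto1\quad\text{if }e(a)=-\half1,\qquad\psi_a\mapsto0\quad\text{if }e(a)\le-1.
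\]
The induced module $\FF_\ell=\Cl_\ell\otimes_{\Cl_\ell^-}S$ is free over $S$.
A basis is obtained by applying to $1\otimes1$ the strictly decreasing monomials in the $\psi_a$ with $e(a)\ge0$.

Let $\FF$ be the tensor product over $S$ of \emph{two} copies of $\FF_\ell$ for each good $\ell$,
restricted with respect to the vectors $1\otimes1$. Let $\mathbf v\in\FF$ be the product of these vectors.
Write $\psi'_a$ and $\psi''_a$ for the action of $\psi_a$ on the two copies.
The tensor product is the ordinary one, so operators on different factors commute. Put
\[
f_a^\ep=\half1(\psi'_a+\ep\,\psi''_a).
\]
For $a,b$ on the same line, expanding the products gives
\begin{equation}\label{frel}
f_a^\ep f_b^{-\ep}+f_b^\ep f_a^{-\ep}=0,\qquad f_a^\ep f_b^\ep+f_b^{-\ep}f_a^{-\ep}=\Delta_{a,b}.
\end{equation}
In particular,
\begin{equation}\label{fdiag}
f_a^+f_a^-=f_a^-f_a^+=0,\qquad(f_a^+)^2+(f_a^-)^2=\Delta_{a,a}.
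\end{equation}
If $e(a)<0$, then $f_a^\ep\mathbf v=0$, except that $f_a^+\mathbf v=\mathbf v$ when $e(a)=-\half1$.

A \textbf{datum} $\nu=(n,\eta)$ consists of
\begin{itemize}
\item a finitely supported symmetric function $n(a,b)\in\Z_{\ge0}$ on the pairs with $b$ on the line of $a^\vee$,
such that $n(a,a)$ is even for bad $a$;
\item a sign $\eta_a$ for each good $a$ with $n(a,a)>0$.
\end{itemize}
The pairs $(\phi,\eta)$ of \S\ref{s3} are the data supported on $e(a)+e(b)\ge0$. For any datum, put
\[
m(\nu)=\prod_{\{a,b\},\,a\ne b}\Delta_{a,b}^{n(a,b)}\prod_{a\text{ bad}}\Delta_{a,a}^{n(a,a)/2}
\prod_{a\text{ good}}(f_a^{\eta_a})^{n(a,a)}\,\mathbf v,
\]
where the last product decreases from left to right along each line.
We call $\nu$ \textbf{admissible} if $n$ is supported on $e(a)+e(b)\ge-1$ and $\eta_a=+$ whenever $e(a)=-\half1$.
In that case, forgetting the pairs with $e(a)+e(b)=-1$ gives a pair $(\phi_\nu,\eta_\nu)$. We have
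\begin{equation}\label{madm}
m(\nu)=m(\phi_\nu,\eta_\nu)\ \text{ if $\nu$ is admissible},\qquad m(\nu)=0\ \text{ otherwise}.
\end{equation}

\begin{lem}\label{basis}
The elements $m(\phi,\eta)$, for all parameters $\phi$ and all characters $\eta$ of $A_\phi$, form a $\Q$-basis of $\FF$.
The linear map $\ev\colon\FF\to\RR(G)\otimes\Q$ with $\ev(m(\phi,\eta))=I(\phi,\eta)$ satisfies
\[
\ev(\Delta_{a,b}\,m)=\Delta(a,b)\rtimes\ev(m)\qquad(m\in\FF).
\]
\end{lem}
\begin{proof}
For a good $a$ with $e(a)\ge0$, consider the commutative algebra
\[
B_a=\Q[\Delta_{a,a},\psi'_a,\psi''_a]/(\psi_a'^2-\Delta_{a,a},\ \psi_a''^2-\Delta_{a,a})
\cong\Q[f_a^+,f_a^-]/(f_a^+f_a^-).
\]
It is free over $\Q[\Delta_{a,a}]$ with basis $1,\psi'_a,\psi''_a,\psi'_a\psi''_a$.
Let $S'\subset S$ be generated by the variables other than these $\Delta_{a,a}$.
By the description of $\FF_\ell$, applying products in decreasing order to $\mathbf v$ gives a linear isomorphism
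$S'\otimes\bigotimes_aB_a\to\FF$.
The elements $1$ and $(f_a^\pm)^k$ with $k\ge1$ form a $\Q$-basis of $B_a$. This proves the first assertion.

Let $e(a)+e(b)\ge0$ and $\phi'=\phi\oplus\Delta(a,b)\oplus\Delta(b,a)$. Then
\[
\Delta_{a,b}\,m(\phi,\eta)=\sum_{\eta'|A_\phi=\eta}m(\phi',\eta').
\]
This follows from \eqref{fdiag} if $a=b$ is good, and from the definition otherwise.
Comparing with \eqref{ind} gives the second assertion, which is trivial for $e(a)+e(b)<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{symbol}]
Put $\pair{a_1^{\ep_1},\dots,a_t^{\ep_t}}=\ev(f_{a_1}^{\ep_1}\cdots f_{a_t}^{\ep_t}\mathbf v)$.
Property (1) follows from \eqref{fdiag} and \eqref{madm}, and (2) is clear.
Property (3) follows from \eqref{frel} and Lemma \ref{basis}.
Induction on the length and on the number of inversions shows that (1)--(3) determine all symbols,
and that the symbols lie in $\RR(G)$.
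\end{proof}

For a clan $\gamma$ with fixed points $j_1<\dots<j_t$, put
\[
\widetilde M_\gamma(X)=\prod_{i<\iota(i)}\Delta_{x_i,x_{\iota(i)}}\cdot
f_{x_{j_1}}^{\ep_{j_1}}\cdots f_{x_{j_t}}^{\ep_{j_t}}\mathbf v,
\]
so that $M_\gamma(X)=\ev(\widetilde M_\gamma(X))$.
We call $X$ \textbf{very dominant} if it is strictly decreasing on each line and $e(x_i)\ge1$ for all $i$.

\begin{proof}[Proof of Lemma \ref{Wmod}]
For very dominant $X$, the $\widetilde M_\gamma(X)$ are distinct members of the basis in Lemma \ref{basis}.
Hence $M_\gamma\mapsto\widetilde M_\gamma$ embeds $\MM$ in the space of functions $\Lambda\to\FF$.
The group $W$ acts on this space by $(w\Theta)(X)=\Theta(Xw)$.
We check that $s=(i,i+1)$ acts on $\widetilde M_\gamma$ by \eqref{action}.
If $\iota$ fixes both $i$ and $i+1$, the corresponding operators are adjacent, and we apply \eqref{frel}.
Otherwise $s$ preserves the relative order of the fixed points, and it only relabels the clan.
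\end{proof}

\subsection{The case of standard modules}
For $c\in\CC$, let $\partial_c$ be the derivation of $S$ defined on the variables by
\[
\partial_c\Delta_{a,b}=\delta_{c,a}\Delta_{a-1,b}+\delta_{c,b}\Delta_{a,b-1}.
\]
The formula also holds when $e(a)+e(b)<0$, since both sides then vanish.
Consequently, the rule $\partial_c\psi_a=\delta_{c,a}\psi_{a-1}$ is compatible with the Clifford relations,
and it extends $\partial_c$ to a derivation of $\Cl_\ell$.
The module $\FF_\ell$ is the quotient of $\Cl_\ell$ by the left ideal generated by the $\psi_a$ with $e(a)\le-1$
and the $\psi_a-1$ with $e(a)=-\half1$. This ideal is stable under $\partial_c$.
We obtain an operator $\partial_c$ on $\FF$ that kills $\mathbf v$ and satisfies the Leibniz rule, with
$\partial_cf_a^\ep=\delta_{c,a}f_{a-1}^\ep$.

\begin{prop}\label{leibniz}
We have $\Jac_c\circ\ev=\ev\circ\partial_c$. Therefore, for all $M\in\MM$ and $X\in\Lambda$,
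\begin{equation}\label{lower}
\Jac_c\,M(X)=\sum_{i\,:\,x_i=c}M(X^{(i)}).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{tadic} and Lemma \ref{basis}, the kernel of $\Jac_c\circ\ev-\ev\circ\partial_c$ is an $S$-submodule of $\FF$.
By \eqref{fdiag}, we have $(f_a^\ep)^{k+2}=\Delta_{a,a}(f_a^\ep)^k$ for $k\ge1$.
So $\FF$ is generated over $S$ by the vectors
\[
m=\prod_a(f_a^{\eta_a})^{k_a}\mathbf v\qquad(a\text{ good},\ e(a)\ge0,\ k_a\le2),
\]
with factors in decreasing order. It suffices to treat these.

If $c$ does not occur in $m$, then $\partial_cm=0$.
If it occurs once, $\partial_c$ replaces $f_c^\ep$ by $f_{c-1}^\ep$.
If it occurs twice, $\partial_c$ replaces $f_c^\ep f_c^\ep$ by
\[
f_{c-1}^\ep f_c^\ep+f_c^\ep f_{c-1}^\ep=\Delta_{c,c-1}+f_c^\ep f_{c-1}^\ep-f_c^{-\ep}f_{c-1}^{-\ep}.
\]
In each case the resulting products are weakly decreasing.
Applying $\ev$ gives the three formulas of Theorem \ref{der}.
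Finally, \eqref{lower} is the Leibniz rule for $\widetilde M_\gamma(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Give $\psi_a$ the degree $d(a)(2e(a)+1)$, and $\Delta_{a,b}$ the degree $2d(a)(e(a)+e(b)+1)$.
The defining relations are homogeneous, so $\FF$ is graded, and all its degrees are non-negative.
The vector $\widetilde M_\gamma(U)$ has degree $\sum_id(u_i)(2e(u_i)+1)$.
Hence it vanishes for all but finitely many $U$ with $u_i\le x_i$ for every $i$.

Now put
\[
Z(X)=\mu^*\bigl(M_\gamma(X)\bigr)-\sum_{U\in\Lambda}D(X,U)\otimes M_\gamma(U).
\]
By \eqref{jacseg}, we have $\Jac_cD(X,U)=\sum_{i:x_i=c}D(X^{(i)},U)$.
Together with \eqref{trans} and \eqref{lower}, this gives
\[
(\Jac_c\otimes\id)Z(X)=\sum_{i\,:\,x_i=c}Z(X^{(i)}).
\]
Let $Z_k(X)$ be the component of $Z(X)$ in $\RR_k\otimes\RR(G)$.
We show by induction on $k$ that $Z_k(X)=0$ for all $X\in\Lambda$.
For $k=0$, only $U=X$ contributes to the sum, so $Z_0(X)=0$.
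For $k>0$, the induction hypothesis shows that $Z_k(X)$ is killed by every $\Jac_c\otimes\id$.
Since $\RR(G)$ is a free abelian group, \eqref{inj} gives $Z_k(X)=0$.
\end{proof}

\subsection{The case of very dominant weights}
The geometric argument in this subsection follows \cite{DHXZ}.

\begin{prop}\label{large}
If $X$ is very dominant, then $L_\gamma(X)=\pi(\phi_{\gamma,X},\eta_{\gamma,X})$ for every clan $\gamma$.
\end{prop}
\begin{proof}
Every clan is $X$-admissible, and $M_\gamma(X)=I(\phi_{\gamma,X},\eta_{\gamma,X})$.
All the $\phi_{\gamma,X}$ have the same infinitesimal parameter $\lambda$, for which
\[
\dim V_c=\dim V_{c^\vee}=\#\{i\mid x_i\ge c\}\qquad(e(c)\ge0).
\]
For a line $\ell$, let $c_\ell\in\ell$ be the element with $0\le e(c_\ell)<1$.
Then $\dim V_{c_\ell}=N_\ell$, and we identify $V_{c_\ell}$ with $E_\ell$.

If $e(c_\ell)=0$, the form on $V$ gives a perfect pairing between $E_\ell$ and $E_{\ell^\vee}$.
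If $e(c_\ell)>0$, then $V_{c_\ell-1}$ is dual to $E_{\ell^\vee}$, so $\xi_{c_\ell}$ amounts to a pairing between
$E_\ell$ and $E_{\ell^\vee}$.
When $\ell=\ell^\vee$, the pairing is symmetric for good $\ell$ and alternating for bad $\ell$.
Indeed, write $c_\ell=\rho|\cdot|^x$, and let $\kappa$ and $\kappa_\rho$ be the signs of the forms on $V$ and $\rho$.
The pairing has sign $(-1)^{2x}\kappa\kappa_\rho$, while $\rho\boxtimes S_{2x+1}$ has sign $(-1)^{2x}\kappa_\rho$.
A point of $\VV_\lambda$ consists of these pairings for the sets $\{\ell,\ell^\vee\}$ with $e(c_\ell)>0$,
together with arbitrary maps $\xi_c$ for $e(c)\ge1$.

Let $\VV^\circ\subset\VV_\lambda$ be the open set where $\xi_c$ is injective for all $c$ with $e(c)>0$.
On $\VV^\circ$ the pairings are perfect. Let $\PP$ be the variety of such systems of perfect pairings.
Since the $x_i$ are distinct, the images of the $V_{x_i}$ in the spaces $E_{\ell_i}$ form full flags.
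We get a map
\[
\VV^\circ\to\BB\times\PP.
\]
Write $H_\lambda=H_0\times H_1$, where $H_1=\prod_{e(c)\ge1}\GL(V_c)$ and $H_0$ acts on the $V_c$ with $|e(c)|<1$.
The map is an $H_0$-equivariant principal $H_1$-bundle, and $H_0$ acts transitively on $\PP$ with stabilizer $K$.
The quotient and induction equivalences \cite[\S2.6]{BL} therefore identify $H_\lambda$-equivariant sheaves on
$\VV^\circ$ with $K$-equivariant sheaves on $\BB$.
This identification preserves intersection cohomology complexes, up to shift, and their stalks.

Let $\xi\in\VV^\circ$ lie over a flag with basis $(v_i)$ and involution $\iota$.
The vector $v_i$ comes from $V_{x_i}$, but not from $V_{x_i+1}$.
For $b\in\ell_i^\vee$ with $e(b)\ge1$, the map $E_{\ell_i}\to V_{b^\vee}$ is, up to sign, the transpose of
$V_b\hookrightarrow E_{\ell_i^\vee}$.
So the $v_i$ with $x_{\iota(i)}\ge b$ map to a basis of $V_{b^\vee}$, and the others map to zero.
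Thus $v_i$ lies on a Jordan string from $V_{x_i}$ to $V_{x_{\iota(i)}^\vee}$.
If $\iota(i)=i$, the sign change of $v_i$ acts by $-1$ on this string, so it represents $\alpha_{x_i}$.
Hence $\LL_\gamma$ corresponds to the local system $\LL_{\eta_{\gamma,X}}$ on $\OO_{\phi_{\gamma,X}}$.

An orbit whose closure meets the open set $\VV^\circ$ is contained in $\VV^\circ$.
So when $(\phi_{\gamma,X},\eta_{\gamma,X})$ is relevant, Theorem \ref{KL} gives
\[
M_\gamma(X)=\sum_{\gamma'}p_{\gamma,\gamma'}\,\pi(\phi_{\gamma',X},\eta_{\gamma',X}).
\]
If it is not relevant, both sides vanish.
Indeed, the dimension and the determinant depend only on $\lambda$.
Also $p_{\gamma,\gamma'}=0$ unless the signs of $\gamma$ and $\gamma'$ have the same product,
because $-1\in K$ acts trivially on $\BB$ and acts on $\LL_\gamma$ by that product.
The matrix $(p_{\gamma,\gamma'})$ is invertible, and the proposition follows.
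\end{proof}

\begin{cor}\label{positive}
If $X$ is dominant, then $L_\gamma(X)$ is a non-negative multiple of an irreducible representation.
\end{cor}
\begin{proof}
Choose a very dominant $X'$ with $x'_i\ge x_i$ for all $i$.
Pass from $X'$ to $X$ by lowering the last coordinate, one unit at a time, until it equals $x_N$.
Then do the same with the previous coordinate, and so on.

Consider a step $Y\mapsto Y^{(i)}$, and put $c=y_i$.
On the line of $c$, the coordinates with $j<i$ satisfy $y_j=x'_j>x'_i\ge c$,
and those with $j>i$ satisfy $y_j=x_j\le x_i<c$.
So $c$ occurs exactly once in $Y$, and it does not occur in $Y^{(i)}$. By \eqref{lower},
\[
\Jac_cL_\gamma(Y)=L_\gamma(Y^{(i)}),\qquad\Jac_c\Jac_cL_\gamma(Y)=0.
\]
The assertion holds for $X'$ by Proposition \ref{large}, and Lemma \ref{isotypic} carries it through each step.
\end{proof}

\subsection{The case of dominant weights}
Fix a dominant $X$.
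For a flag in $\BB$ and $a\in\CC$, let $F_a$ be the sum of the $F_i$ with $x_i\ge a$.
Let $\BB_X$ be the variety of partial flags $(F_a)_a$, and let $q\colon\BB\to\BB_X$ be the projection.
It is smooth, with connected fibers.

The image $q(\OO_\iota)$ is classified by the function
\[
n_\iota(a,b)=\#\{i\mid x_i=a,\ x_{\iota(i)}=b\},
\]
and we denote it by $\OO_{n_\iota}$.
On $\OO_n$, the pairing $F_a\times F_b\to\C$ has rank $\sum_{a'\ge a,\,b'\ge b}n(a',b')$.
The stabilizer of a point of $\OO_n$ is an extension, by a unipotent group, of
\[
\prod_{\{a,b\},\,a\ne b}\GL_{n(a,b)}\times\prod_{a\text{ bad}}\Sp_{n(a,a)}\times\prod_{a\text{ good}}\mathrm{O}_{n(a,a)}.
\]
Thus the irreducible equivariant local systems $\LL_\nu$ on the orbits in $\BB_X$ are indexed by the data
$\nu=(n,\eta)$ with $\sum_bn(a,b)=\#\{i\mid x_i=a\}$ for all $a$. We call these the \textbf{data of weight $X$}.

For a fixed point $i$ of $\iota$, the sign change of $v_i$ maps to a reflection in $\mathrm{O}_{n(x_i,x_i)}$.
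Hence $q^*\LL_\nu$ restricts to $\LL_\gamma$ on $\OO_\iota$ if and only if $n=n_\iota$ and $\eta_{x_i}=\ep_i$ for all
fixed points $i$. In that case we say that $\gamma$ \textbf{lies over} $\nu$, and we write $\gamma\to\nu$.

\begin{lem}\label{reduced}
\begin{enumerate}
\item For every clan $\gamma$, we have $M_\gamma(X)=\sum_{\nu\,:\,\gamma\to\nu}\ev(m(\nu))$.
\item Over each datum $\nu=(n,\eta)$ of weight $X$ there lies a unique $X$-reduced clan $\gamma_\nu$.
Its orbit is open in $q^{-1}(\OO_n)$.
The map $\nu\mapsto\gamma_\nu$ is a bijection onto the set of $X$-reduced clans,
and $\gamma_\nu$ lies over no other datum.
\item The clan $\gamma_\nu$ is $X$-admissible if and only if $\nu$ is admissible, and then its pair is $(\phi_\nu,\eta_\nu)$.
An admissible datum of weight $X$ is determined by $(\phi_\nu,\eta_\nu)$, and its function $n$ is determined by $\phi_\nu$.
\end{enumerate}
\end{lem}
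\begin{proof}
(1) Let $a$ be good with $n_\iota(a,a)>0$.
In $\widetilde M_\gamma(X)$, collect the operators $f_a^{\ep_i}$ and the factors $\Delta_{a,a}$.
By \eqref{fdiag}, their product is the sum of $(f_a^{\eta_a})^{n_\iota(a,a)}$ over the signs $\eta_a$ that agree with
all these $\ep_i$. Multiplying over $a$ gives (1).

(2) For an involution $\iota$ with $n_\iota=n$, put $B(a,b)=\{i\mid x_i=a,\ x_{\iota(i)}=b\}$.
Condition (A1) is equivalent to the following description.
\begin{itemize}
\item For each $a$, the sets $B(a,b)$ are intervals, arranged in decreasing order of $b$.
\item For $a\ne b$, the map $\iota\colon B(a,b)\to B(b,a)$ is increasing.
\item On $B(a,a)$, the map $\iota$ is the identity if $a$ is good.
If $a$ is bad, it pairs the first element with the second, the third with the fourth, and so on.
\end{itemize}
Only the bad case needs a comment.
If $k$ is the first element of $B(a,a)$ and $j=\iota(k)$, then $\iota(j-1)>\iota(j)$.
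So (A1) forces $\iota(j-1)=j$, that is, $j=k+1$. One then continues with the remaining elements.

Thus exactly one $\iota$ with $n_\iota=n$ satisfies (A1).
For this $\iota$ and good $a$, the set $B(a,a)$ is an interval of fixed points.
So the signs that satisfy (A2) correspond bijectively to the families $\eta$.

It remains to see that this $\iota$ gives the open orbit.
The variety $q^{-1}(\OO_n)$ is a union of finitely many orbits, so one of them is open.
Suppose that an involution $\iota$ violates (A1) at $i$.
Replace $v_i$ by $v_i+tv_{i+1}$ with $t\neq0$.
This does not change the image of the flag in $\BB_X$, but it increases the rank of the pairing on
$F_i\times F_{\iota(i+1)}$.
(If $\iota(i+1)=i$, the line is good, and the new vector is not isotropic.)
Letting $t\to0$, we see that $\OO_\iota$ is not open in $q^{-1}(\OO_n)$.

(3) The first sentence is a comparison of definitions.
For each $a$ there is exactly one $b$ on the line of $a^\vee$ with $e(a)+e(b)=-1$.
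The value $n(a,b)$ is recovered from $\phi_\nu$ and from $\sum_{b'}n(a,b')=\#\{i\mid x_i=a\}$.
The forgotten signs are all $+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For data $\nu',\nu$ of weight $X$, let $\bar p_{\nu',\nu}$ be the multiplicity of $\LL_{\nu'}$ in the restriction of
$\bigoplus_k\mathcal H^k\IC(\LL_\nu)$ to the orbit of $\nu'$.
This matrix is unitriangular, so we may define $\bar L_\nu\in\RR(G)$ by
\begin{equation}\label{bar}
\ev(m(\nu'))=\sum_\nu\bar p_{\nu',\nu}\,\bar L_\nu.
\end{equation}
Since $q$ is smooth with connected fibers, Lemma \ref{reduced} (2) shows that
$q^*\IC(\LL_\nu)$ is a shift of $\IC(\LL_{\gamma_\nu})$. Hence
\[
p_{\gamma,\gamma_\nu}=\sum_{\nu'\,:\,\gamma\to\nu'}\bar p_{\nu',\nu}.
\]
By Lemma \ref{reduced} (1) and \eqref{bar}, we get $M_\gamma(X)=\sum_\nu p_{\gamma,\gamma_\nu}\bar L_\nu$ for every $\gamma$.
Compare this with
\begin{equation}\label{ML}
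M_\gamma(X)=\sum_{\gamma'}p_{\gamma,\gamma'}L_{\gamma'}(X).
\end{equation}
As $(p_{\gamma,\gamma'})$ is invertible, we find that $L_{\gamma_\nu}(X)=\bar L_\nu$,
and that $L_\gamma(X)=0$ if $\gamma$ is not $X$-reduced.

Now let $\gamma=\gamma_\nu$ with $\nu=(n,\eta)$, so that $M_\gamma(X)=\ev(m(\nu))$.
Suppose that $\nu$ is not admissible, or that $(\phi_\nu,\eta_\nu)$ is not relevant.
Then $M_\gamma(X)=0$.
By Corollary \ref{positive}, each term on the right of \eqref{ML} is a non-negative multiple of an irreducible
representation. Since $p_{\gamma,\gamma}=1$, we conclude that $L_\gamma(X)=0$, as claimed.

Suppose finally that $\nu$ is admissible and that $(\phi_\nu,\eta_\nu)$ is relevant.
Inverting \eqref{bar} and using \eqref{madm}, we obtain
\[
L_\gamma(X)=I(\phi_\nu,\eta_\nu)+\sum_{\nu'}k_{\nu'}\,I(\phi_{\nu'},\eta_{\nu'}),\qquad k_{\nu'}\in\Z,
\]
where $\nu'=(n',\eta')$ runs over admissible data such that $\OO_n$ lies in the boundary of $\OO_{n'}$.
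For $e(a)+e(b)\ge0$, the rank of the pairing on $F_a\times F_b$ is $r_{a,b}(\phi_\nu)$ on $\OO_n$,
and $r_{a,b}(\phi_{\nu'})$ on $\OO_{n'}$.
By semicontinuity, $r_{a,b}(\phi_{\nu'})\ge r_{a,b}(\phi_\nu)$.
Moreover $\phi_{\nu'}\ne\phi_\nu$ by Lemma \ref{reduced} (3). Therefore $|\phi_{\nu'}|>|\phi_\nu|$.
By \eqref{tri}, the representation $\pi(\phi_\nu,\eta_\nu)$ occurs in $L_\gamma(X)$ with multiplicity exactly one.
Corollary \ref{positive} now gives $L_\gamma(X)=\pi(\phi_\nu,\eta_\nu)$.

Distinct $X$-admissible clans give distinct pairs by Lemma \ref{reduced} (2) and (3).
For the last assertion, the frame of $X$ satisfies our assumptions on the $N_\ell$,
because $n_\phi$ is symmetric and $n_\phi(a,a)$ is even for bad $a$.
The datum $\nu=(n_\phi,\eta)$ is admissible of weight $X$, and we take $\gamma=\gamma_\nu$.
\end{proof}

\subsection{Composition factors of Jacquet modules}
\begin{proof}[Proof of Theorem \ref{main3}]
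By linearity, Theorem \ref{main1} holds with $L_\gamma$ in place of $M_\gamma$.
Each weight can be written as $Uw$ for a unique dominant $U$ and for exactly $|W_U|$ elements $w\in W$.
Using Lemma \ref{Wmod} and Theorem \ref{GL}, we get
\begin{align*}
\mu^*\bigl(L_\gamma(X)\bigr)
&=\sum_{U\text{ dominant}}\frac1{|W_U|}\sum_{w\in W}D(X,Uw)\otimes(wL_\gamma)(U)\\
&=\sum_{U\text{ dominant}}\frac1{|W_U|}\sum_{y\in W}\tau_y(X,U)\otimes(C_yL_\gamma)(U).
\end{align*}
Expanding $C_yL_\gamma$ gives the stated formula.
By Theorem \ref{main2}, each $\tau_y(X,U)\otimes L_{\gamma'}(U)$ is irreducible or zero.

Suppose that it is nonzero.
The segments of $\tau_y(X,U)$ determine the pairs $(x_i,u_{y(i)})$ with $u_{y(i)}<x_i$.
The remaining entries of $X$ are those with $u_{y(i)}=x_i$.
So $\tau_y(X,U)$ determines the multiset of all pairs $(x_i,u_{y(i)})$.
This multiset determines $U$ and the double coset $W_UyW_X$, and hence its longest element $y$.
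Once $U$ is known, $L_{\gamma'}(U)$ determines $\gamma'$ by Theorem \ref{main2}.
Thus the nonzero terms are pairwise non-isomorphic.
\end{proof}

\end{document}
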